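\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\oV}{\overline{\mathcal V}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Nielsen realization for infinite groups]{The Nielsen realization problem for infinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Nielsen realization by homeomorphisms, on high dimensional closed aspherical manifolds with centerless fundamental group, fails for $\Z^2$, for the fundamental groups of all closed aspherical surfaces and closed hyperbolic $3$-manifolds, and for every right-angled Artin group or limit group that is not free. In these examples the relations of the group cannot be realized even up to isotopy. They come from a criterion valid for an arbitrary group $G$: within the range of the Farrell--Jones conjecture, all homotopy actions of $G$ with finite image lift to the mapping class group if and only if the Sylow pro-$2$ subgroups of the profinite completion of $G$ are free.
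\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed aspherical manifold with fundamental group $\pi$. There are homomorphisms
$$\Homeo(M)\to\pi_0\Homeo(M)\to\Out(\pi),$$
and the last group is the group of homotopy classes of homotopy equivalences of $M$. We call a homomorphism $\rho:G\to\Out(\pi)$ a \emph{homotopy action} of $G$. The generalized Nielsen problem asks whether $\rho$ lifts to $\Homeo(M)$. Raymond and Scott \cite{RS} showed that the center of $\pi$ can give an algebraic obstruction, so the problem is posed for centerless $\pi$.

For finite groups and surfaces the answer is yes, by Kerckhoff \cite{Ke}. In high dimensions Block and Weinberger \cite{BW} found a counterexample with $G=\Z/2$, while Davis and L\"uck \cite{DL} and Kremer \cite{Kr} have positive results for certain finite groups.

Block and Weinberger also drew attention to infinite $G$. Here the mapping class group of a surface of large genus does not lift, by Morita \cite{Mo} for diffeomorphisms and by Markovic \cite{Ma} for homeomorphisms. There are smooth counterexamples on exotic tori \cite{BKKT}. In dimension four, a recent preprint \cite{OAI} gives a single homotopy equivalence that is not homotopic to a homeomorphism. In dimensions at least five, however, the Borel conjecture for $M$ implies that every homotopy action of a free group lifts, and we know of no topological counterexample in the literature with $G$ torsion free. For instance, are two commuting outer automorphisms always induced by commuting homeomorphisms?

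We shall see that they are not, and that in several familiar classes of groups only the free ones can always be realized. The failure already occurs at the first of the two lifting steps.

Call a compact connected aspherical PL manifold \emph{admissible} if it has dimension at least $11$ and its fundamental group satisfies the Farrell--Jones conjectures in $K$- and $L$-theory. All CAT(0) groups satisfy these conjectures \cite{BL,We}. If $M$ is closed and admissible and $\pi$ is centerless, there is an exact sequence
\begin{equation}\label{mcg}
1\to\oV(\pi)\to\pi_0\Homeo(M)\to\Out(\pi)\to1 .
\end{equation}
Here $\oV(\pi)$ is the $\F$-vector space with basis the nontrivial conjugacy classes of $\pi$, each class being identified with its inverse (see Theorem \ref{known}). This gives a positive result. Write $\wh G$ for the profinite completion of $G$.

\begin{prop}\label{positive}
Suppose that the Sylow pro-$2$ subgroups of $\wh G$ are free pro-$2$ groups. If $M$ is closed and admissible and $\pi$ is centerless, then every $\rho:G\to\Out(\pi)$ with finite image lifts to $\pi_0\Homeo(M)$.
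\end{prop}

\begin{proof}
Since $\rho$ has finite image, $\oV(\pi)$ is a discrete $\wh G$-module of exponent two, and the obstruction in $H^2(G;\oV(\pi))$ comes from $H^2(\wh G;\oV(\pi))$. The hypothesis says that $\operatorname{cd}_2\wh G\le1$ \cite[I.3.3, I.4.2]{Se}, so this group is zero.
\end{proof}

The main theorem is the converse. It places no other restriction on $G$.

\begin{thm}\label{main}
Let $G$ be a group such that the Sylow pro-$2$ subgroups of $\wh G$ are not free. Then there are a closed aspherical PL manifold $M$ of dimension at least $17$, with fundamental group $\pi$, and a homomorphism $\rho:G\to\Out(\pi)$ such that:
\begin{enumerate}
\item $\pi$ is centerless and acts freely and cocompactly on a CAT(0) cube complex.
\item $\rho$ does not lift to $\pi_0\Homeo(M)$. In particular it is not induced by any action of $G$ on $M$.
\item $\rho$ has finite image.
\end{enumerate}
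If a subgroup of finite index in $G$ embeds in a right-angled Artin group, then in place of (3) one can arrange:
\begin{enumerate}
\item[($3'$)] $\rho$ is injective.
\end{enumerate}
\end{thm}

Right-angled Artin groups are always taken to be finitely generated.

\begin{cor}\label{criterion}
The following are equivalent for a group $G$.
\begin{enumerate}
\item Every homotopy action of $G$ with finite image, on a closed admissible manifold $M$ with centerless fundamental group, lifts to $\pi_0\Homeo(M)$.
\item The Sylow pro-$2$ subgroups of $\wh G$ are free.
\end{enumerate}
\end{cor}

For the Nielsen problem in its usual form, concerning subgroups of $\Out(\pi)$, we obtain the following.

\begin{thm}\label{examples}
Let $G$ be a right-angled Artin group, a limit group, or the fundamental group of a closed aspherical surface or closed hyperbolic $3$-manifold. Unless $G$ is free, there is a closed aspherical manifold $M$, with centerless CAT(0) fundamental group $\pi$, and a subgroup of $\Out(\pi)$ isomorphic to $G$ that does not lift to $\pi_0\Homeo(M)$. For right-angled Artin groups, such as $\Z^2$, and for orientable surface groups, $M$ can be taken of dimension $19$.
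\end{thm}

The homotopy actions that we construct for these theorems become realizable on a subgroup of finite index. A separate and elementary argument shows that even this can fail.

\begin{thm}\label{virtual}
There is a closed aspherical $8$-manifold $M$ with centerless fundamental group $\pi$, and a subgroup $\Z^2\subset\Out(\pi)$, no finite index subgroup of which lifts to $\Homeo(M)$.
\end{thm}

\begin{rem}
The proof of Theorem \ref{main} sees only the prime $2$, and says nothing about actions of groups of odd order. We do not know whether its hypothesis holds for every finitely generated non-free subgroup of a right-angled Artin group.
\end{rem}

\section{The construction}

Theorem \ref{main} is proved in three stages. First we build a manifold $D$, homotopy equivalent to a circle, with an involution of $\partial D$ that extends to a homeomorphism $f$ of $D$, but to none whose square is isotopic to the identity rel boundary. Next we pass to the mapping torus $K$ of $f$. Its boundary carries two commuting involutions whose extensions to $K$ cannot commute up to isotopy. Finally we assemble copies of $K$ along a finite $G$-set and close up by reflections.

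The use of intersection numbers of fixed sets in the first stage follows the embedding theory examples of \cite{BW}. What we add is that, taken modulo $8$, these numbers obstruct realization up to isotopy. Mapping tori of homotopy involutions were used by Cappell, Weinberger and Yan \cite{CWY} to obstruct circle actions. The reflection trick is due to Davis \cite{Da}.

\subsection{Concordance theory input}

For a compact manifold $N$, let $\cC(N)$ be the group of components of the space of topological concordances. These are the homeomorphisms of $N\times[0,1]$ that fix $N\times0\cup\partial N\times[0,1]$ pointwise. Let $\cT(N)$ be the group of isotopy classes rel $\partial N$ of homeomorphisms that are homotopic to the identity rel $\partial N$. If $N$ is aspherical, $\partial N$ is connected and $\pi_1\partial N\to\pi_1N$ is onto, then every homeomorphism fixing $\partial N$ pointwise represents an element of $\cT(N)$.

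Let $\cV(\pi)$ be the $\F$-vector space with basis the nontrivial conjugacy classes of $\pi$, and let $u\mapsto\bar u$ be induced by inversion. Thus $\oV(\pi)=\cV(\pi)/\{u+\bar u\}$. We use the following known results.

\begin{thm}\label{known}
Let $N$ be admissible, with fundamental group $\pi$.
\begin{enumerate}
\item[(a)] A self homotopy equivalence of $N$ that restricts to a homeomorphism of $\partial N$ is homotopic rel $\partial N$ to a homeomorphism.
\item[(b)] $\cC(N)\cong\cV(\pi)$, naturally for homeomorphisms and codimension zero embeddings.
\item[(c)] If $\partial N\ne\emptyset$ or $\pi$ is centerless, then restriction to $N\times1$ induces an isomorphism $\oV(\pi)\cong\cT(N)$.
\item[(d)] If $Y$ is closed and $N\times Y$ is admissible, then the product with $\id_Y$ corresponds under (b) to $\chi(Y)$ times the map induced by $\pi\to\pi\times\pi_1Y$.
\end{enumerate}
\end{thm}

Part (a) is the Borel conjecture, which follows from the Farrell--Jones conjectures. Part (b) is the theorem of Hatcher and Wagoner \cite{HW}, \cite[\S3]{Ha}, as corrected by Igusa \cite{Ig}. Only the term $\operatorname{Wh}_1^+(\pi;\Z/2)=\cV(\pi)$ remains, because $\pi_2N$, $\operatorname{Wh}_2(\pi)$ and $\operatorname{Wh}_3(\pi)$ vanish. The group $\cC(N)$ depends only on a neighborhood of the $3$-skeleton, which is smoothable, and there it agrees with its smooth analogue \cite{BLR,BuL}.

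Part (c) is the bottom of Hatcher's spectral sequence \cite[\S\S2, 4]{Ha}; compare \cite[\S4]{ELPUW}. Indeed, (a) for $N\times[0,1]$ and $N\times[0,1]^2$ gives an exact sequence
$$\cC(N\times[0,1])\to\cC(N)\to\cT(N)\to0,$$
and the first map is $u\mapsto u+\bar u$ by the duality formula of \cite{HW}. Part (d) is the product formula for concordances \cite{Ha,BuL2}. The sequence \eqref{mcg} follows from (a) and (c).

\subsection{Intersection theory technique}

\begin{prop}\label{involution}
There are a compact smooth $16$-manifold $D\simeq S^1$, with $\partial D$ connected and $\pi_1\partial D\to\pi_1D$ an isomorphism, and a smooth involution $\tau$ of $\partial D$ inducing $-1$ on $\pi_1$, with the following property. If $f$ is a homeomorphism of $D$ extending $\tau$, then $f^2$ is not isotopic to the identity rel $\partial D$.
\end{prop}

\begin{proof}
\emph{Step 1. An equivariant link.}
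Let $U=\R\times D^{15}$, where $D^{15}\subset\R^7\times\R^8$ is the unit disc. For $s\in\frac12\Z$ put
$$c_s(r,u,v)=(2s-r,-u,v).$$
These involutions preserve orientation and generate an infinite dihedral group $D_\infty$. Its translation subgroup is generated by $t(r,u,v)=(r+1,u,v)$. The fixed set of $c_s$ is an $8$-disc $F_s$, which we orient by the coordinate $v$. In $\partial U=\R\times S^{14}$, disjoint $7$-cycles have a linking number $\operatorname{lk}$, which is symmetric.

Near a point of $\partial F_s$, the involution $c_s$ of $\partial U$ is modeled on $c=(1,-1)$ acting on $\R^7\times\R^8$. In this model consider the sphere
$$\mu(z)=(z',(2+z_8)z),\qquad z=(z',z_8)\in S^7 .$$
It links the fixed set once. The complement of the fixed set fibers over $S^7$, with fiber coordinates given by the $\R^7$ factor and the radius minus $2$. In these coordinates $\mu$ and $c\mu$ are the disjoint sections $z\mapsto z$ and $z\mapsto-z$. If we translate $\mu$ far along a ray in $\R^7$, it crosses $c\mu$ exactly once, transversally, and ends up unlinked from it. So $\operatorname{lk}(\mu,c\mu)=\pm1$. Reflecting in a coordinate of $\R^7$ gives a sphere $\mu'$ for which this number has the opposite sign.

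Let $a$ be a copy of $\mu$ in a small invariant ball centered on $\partial F_0$. Take copies of $\mu$ and $\mu'$ in disjoint small invariant balls centered on $\partial F_{1/2}$, both oriented to link $\partial F_{1/2}$ positively. Let $b$ be the connected sum of these two spheres and a small meridian of $a$, along thin tubes around arcs in general position. The translates of $a$ and $b$ under $D_\infty$ are disjoint from each other and from all $\partial F_s$. In these dimensions $a$ and $b$ are each unknotted, and we frame each by a spanning disc.

Attach $8$-handles to $U$ equivariantly along all the translates, and call the result $\wt W$. The quotient $W=\wt W/\langle t\rangle$ is a compact manifold with an involution. The group $H_8(\wt W)$ is the free $\Z[D_\infty]$-module on the classes $\alpha,\beta$ of the handles on $a,b$. Intersection numbers in $\wt W$ are given by linking numbers in $\partial U$. With suitable orientations, and for some $\epsilon=\pm1$, we get
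\begin{equation}\label{form}
\begin{gathered}
\alpha\cdot\gamma\alpha=\epsilon\,\delta_{\gamma,c_0},\qquad
\alpha\cdot\gamma\beta=\delta_{\gamma,1},\qquad
\beta\cdot\gamma\beta=0\qquad(\gamma\in D_\infty),\\
F_s\cdot\alpha=\delta_{s,0},\qquad F_s\cdot\beta=2\,\delta_{s,1/2}.
\end{gathered}
\end{equation}
In $\beta\cdot c_{1/2}\beta$ the contributions of $\mu$ and $\mu'$ cancel.

\smallskip
\emph{Step 2. The manifold $D$.}
Over $\Z[t^{\pm1}]$, the module $H_8(\wt W)$ has basis $\alpha,c_0\alpha,\beta,c_0\beta$. The last two classes are represented by immersed spheres in $W$ with trivial normal bundles, and all equivariant intersection numbers between them vanish. Wall's self-intersection invariants vanish too, since the spheres are even dimensional and $\pi_1W=\Z$. So the spheres can be made embedded and disjoint. They have algebraic duals $\alpha,c_0\alpha$, and hence surgery on them kills $H_8(\wt W)$ without creating any other homology \cite[Chapter 5]{Wa}.

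Let $D$ be the result. Then $D\simeq S^1$ and $\partial D=\partial W$. This boundary comes from $S^1\times S^{14}$ by surgery on $7$-spheres, so it has the required fundamental group. Let $\tau$ be the restriction of the involution of $W$. Since $D$ is aspherical, the identity of $\partial W$ extends to a map $\phi:W\to D$.

\smallskip
\emph{Step 3. Intersections of the fixed discs in $D$.}
For $s\ne s'$ let $m(s,s')$ be the intersection number of $\phi(F_s)$ and $\phi(F_{s'})$ in the universal cover $\wt D$. We claim that
\begin{equation}\label{numbers}
m(\tfrac12,-\tfrac12)=\pm4,\qquad
m(s,s')=0\ \text{ if $s,s'\in\Z$ or $|s-s'|\ge\tfrac32$.}
\end{equation}
By duality $\partial\wt D$ has the homology of $S^{14}$, so $\partial F_s$ bounds a chain $C_s$ in it. Since $\wt D$ is contractible, $m(s,s')$ is, up to sign, the intersection number of $C_s$ with $\partial F_{s'}$ in $\partial\wt D$. Put $v_s=[F_s-C_s]\in H_8(\wt W)$. Then $v_s\cdot x=F_s\cdot x$ for every $x\in H_8(\wt W)$. As the discs $F_s$ are disjoint in $\wt W$, it follows that $m(s,s')=\pm v_s\cdot v_{s'}$.

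By \eqref{form}, the basis dual to $\{\gamma\alpha,\gamma\beta\}$ consists of the translates of $\alpha^*=\beta$ and $\beta^*=\alpha-\epsilon c_0\beta$, and
$$\alpha^*\cdot\gamma\alpha^*=0,\qquad
\alpha^*\cdot\gamma\beta^*=\delta_{\gamma,1},\qquad
\beta^*\cdot\gamma\beta^*=-\epsilon\,\delta_{\gamma,c_0}.$$
Moreover
$$v_s=\sum_{\gamma(0)=s}\gamma\alpha^*\quad(s\in\Z),\qquad
v_s=2\sum_{\gamma(1/2)=s}\gamma\beta^*\quad(s\notin\Z).$$
The only nonzero products of basis elements are $\gamma\alpha^*\cdot\gamma\beta^*$ and $\gamma\beta^*\cdot\gamma c_0\beta^*$. The first kind occurs in $v_s\cdot v_{s'}$ only if $|s-s'|=\frac12$. The second occurs only if $s,s'\notin\Z$ and $|s-s'|=1$, and it occurs exactly once for $s=\frac12$, $s'=-\frac12$. This proves \eqref{numbers}.

\smallskip
\emph{Step 4. An equivariant intersection number.}
Let $Z=W\cup_\partial W$ be the double, with the doubled involution, and let $N=W\cup_\partial D$. Extend $\phi$ by the identity of the first half to a map $\phi:Z\to N$. We use a hat for the $5$-fold cyclic covers of these manifolds. The dihedral group $D_\infty/\langle t^5\rangle$ acts on $\wh Z$. Write $c_\pm=c_{\pm1/2}$, and define
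$$j_\pm:\wh Z\to\wh N\times\wh N,\qquad j_\pm(x)=(\phi x,\phi c_\pm x).$$
The map $j_\pm$ is equivariant for $c_\pm$ on the source and the interchange $\sigma$ on the target.

The manifolds $\wh Z$ and $\wh N$ are orientable and have $H^2(-;\F)=0$, so they are spin. A spin structure on $\wh Z$ is the same as one on $U/\langle t^5\rangle$. The involutions $c_\pm$ preserve the one given by the product framing, and $\sigma$ preserves a product spin structure with equal factors. The fixed sets have codimensions $8$ and $16$, which are divisible by $4$. So all three involutions lift to involutions of the spin structures \cite[\S8]{AB}. We can therefore form Gysin classes in $\Z/2$-equivariant $KO$-theory, and set
$$\xi=\int_{\wh N\times\wh N}(j_+)_!1\cdot(j_-)_!1\ \in RO(\Z/2).$$
Write $\xi=n_0+n_1\lambda$, where $\lambda$ is the sign representation.

We complexify and compute the character of $\xi$ at $\sigma$ by the localization theorem \cite{AS}. It is an integral over the diagonal $\wh N$, with one term for each pair of components $F_+,F_-$ of the fixed sets of $c_+,c_-$. The integrand is the product of the Poincar\'e duals of $\phi(F_+)$ and $\phi(F_-)$ with a constant, plus terms of higher degree. The higher terms vanish, since this product already has degree $16$. The equivariant spin Euler class of a normal bundle of rank $r$ has leading term $\pm(2i)^{r/2}$. The constant is therefore $\pm(2i)^8/((2i)^4(2i)^4)=\pm1$, and
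$$n_0-n_1=\sum_{F_+,F_-}\pm\,\phi(F_+)\cdot\phi(F_-).$$
The fixed set of $c_+$ consists of the doubles of $F_{1/2}$ and $F_3$, and that of $c_-$ of the doubles of $F_{-1/2}$ and $F_2$. Their images are disjoint in the half $\wh W$ of $\wh N$. In the half $\wh D$, the discs with indices $s,s'$ have intersection number $\sum_l m(s+5l,s')$. By \eqref{numbers},
\begin{equation}\label{four}
n_0-n_1=\pm4 .
\end{equation}

\smallskip
\emph{Step 5. A bundle over $\RP^2$.}
Now suppose that $f$ extends $\tau$ and that $f^2$ is isotopic to the identity rel boundary. The isotopy extends the mapping torus of $f$, regarded as a bundle over $\RP^1$, to a $D$-bundle over $\RP^2$ with boundary $\partial D\times_{\Z/2}S^2$. Gluing on $W\times_{\Z/2}S^2$ gives an $N$-bundle $E\to\RP^2$ with $\pi_1E=D_\infty$.

Let $\wh E$ be the cover corresponding to $\langle t^5\rangle$. It is an $\wh N$-bundle $p:\wh E\to S^2$ containing $\wh W\times S^2$. The group $D_\infty/\langle t^5\rangle$ acts \emph{freely} on it, and $c_\pm$ cover the antipodal map.

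The pair $(W,\partial W)$ is $2$-connected and $D$ is a $K(\Z,1)$. Obstruction theory therefore gives:
\begin{itemize}
\item an equivariant map $\Phi:\wh Z\times S^2\to\wh E$ over $S^2$, extending the identity of $\wh W\times S^2$ and taking the second half into the $\wh D$-bundle;
\item a map $\theta:\wh E\to\wh N$, extending the projection $\wh W\times S^2\to\wh W$ and taking the $\wh D$-bundle into $\wh D$, which is a homotopy equivalence on each fiber;
\item a homotopy from $\theta\Phi$ to the map $(x,y)\mapsto\phi x$.
\end{itemize}
Put
$$P'=\{(e,e')\in\wh E\times\wh E: p(e')=-p(e)\}/(\Z/2),\qquad
P=(\wh N\times\wh N)\times_{\Z/2}S^2,$$
where $\Z/2$ interchanges the two factors. These are bundles of closed manifolds over $\RP^2$, and $(e,e')\mapsto(\theta e,\theta e',p(e))$ defines a fiber homotopy equivalence $\Theta:P'\to P$. Define
$$J_\pm:\wh Z\times_{\langle c_\pm\rangle}S^2\to P',\qquad
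J_\pm(x,y)=(\Phi(x,y),c_\pm\Phi(x,y)).$$
The image of $J_\pm$ lies in the graph of $c_\pm$. The two graphs are invariant under the interchange, and they are disjoint because the dihedral action is free. So $J_+$ and $J_-$ have disjoint images. On the other hand, applying the homotopy above in both coordinates shows that $\Theta J_\pm$ is fiberwise homotopic to $j_\pm\times_{\Z/2}\id_{S^2}$.

\smallskip
\emph{Step 6. The contradiction.}
Let $B$ be the boundary of a tubular neighborhood of $\RP^2$ in $\R^7$. It is a closed spin manifold, and $B\to\RP^2$ has a section. Pull back all the bundles and maps of Step 5 to $B$.

The total space $P_B$ is a closed spin manifold, and so are the sources of the two maps. Transport the $KO$ fundamental class of $P_B$ to $P'_B$ by $\Theta$. Since $\Theta$ has degree $\pm1$, this is a $KO$-orientation of the topological manifold $P'_B$, and $\Theta$ respects Poincar\'e duality. The dual of a homology class carried by a compact set is supported in any neighborhood of that set \cite[Chapter 14]{Sw}. Hence the classes dual to $J_+$ and $J_-$ have product zero.

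Under $\Theta$ these are the classes on $P_B$ associated with $(j_\pm)_!1$. Integrating over the fibers of $P_B\to B$, we see that $\xi$ has image zero in $KO(B)$, and therefore in $KO(\RP^2)$. Taking ranks gives $n_0+n_1=0$. Taking Stiefel--Whitney classes gives $(1+w)^{n_1}=1$ in $\F[w]/(w^3)$, so $4$ divides $n_1$. Thus $8$ divides $n_0-n_1$, contrary to \eqref{four}.
\end{proof}

\subsection{Mapping torus technique}

Let $Q=(\Z/2)^2$, and let $x,y$ be the standard basis of $H^1(Q;\F)$.

The involution $\tau$ extends to a homotopy equivalence of $D$, and by Theorem \ref{known}(a) to a homeomorphism $f$. Triangulate $D$ so that $\tau$ is simplicial. Since $H^3(D,\partial D;\Z/2)=0$, we may take $f$ to be PL, by Kirby--Siebenmann. Put
$$K=D\times[0,1]\big/\,(d,1)\sim(fd,0).$$
This is an admissible $17$-manifold. Its fundamental group, which is also that of $\partial K$, is the Klein bottle group $\langle t,z\mid ztz^{-1}=t^{-1}\rangle$. The group $Q$ acts on $\partial K$ through the commuting PL involutions
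$$(d,s)\mapsto(\tau d,s),\qquad(d,s)\mapsto(\tau d,1-s).$$
For $k\ge1$ let $\ell_k:\cT(K)=\oV(\pi_1K)\to\F$ be the coefficient of the class of $t^{\pm k}$.

\begin{prop}\label{klein}
Each $e\in Q$ extends to a homeomorphism $A_e$ of $K$ preserving the subgroup $\langle t\rangle$. For some $k\ge1$, the cocycle $\ell_k(A_eA_{e'}A_{ee'}^{-1})$ represents a class
$$q=xy+\epsilon_1x^2+\epsilon_2y^2\in H^2(Q;\F),\qquad\epsilon_1,\epsilon_2\in\F .$$
\end{prop}

\begin{proof}
By Theorem \ref{known}(c) there is a concordance $\Psi$ of $D$ that restricts to $f^2$ on $D\times1$. Let $u=\sum u_jt^j\in\cV(\Z)$ be its class. By Proposition \ref{involution} the image of $u$ in $\oV(\Z)$ is nonzero. This means that $u_j\ne u_{-j}$ for some $j$, so $u+\bar u\ne0$.

On $D\times[0,1]$ define
$$A(d,s)=(fd,s),\qquad J(d,s)=(f^{-1}d,1-s),\qquad A'=J\Psi .$$
We have $A'(d,0)=(f^{-1}d,1)\sim(d,0)$ and $A'(d,1)=(fd,0)\sim(d,1)$. So $A'$ descends to a homeomorphism of $K$, as does $A$. They extend the two generators of $Q$ and preserve $\langle t\rangle$. We take $1,A,A',AA'$ as the $A_e$.

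Since $A$ commutes with $J$, the commutator of $A'$ and $A$ is
$$\kappa=A'^{-1}A^{-1}A'A=\Psi^{-1}\,(A^{-1}\Psi A).$$
It is the identity on the whole boundary of $D\times[0,1]$. As a concordance of $D$ it has class $u+\bar u\neq0$, by naturality, because $f$ inverts $t$. In particular $\kappa$ is nonzero in $\cT(D\times[0,1])=\oV(\Z)$. Choose $k$ so that the coefficient of $t^{\pm k}$ in it is $1$. The only conjugates of $t^j$ in $\pi_1K$ are $t^{\pm j}$, so $\ell_k(\kappa)=1$.

Consider the homeomorphisms of $K$ that restrict to an element of $Q$ on $\partial K$, modulo isotopy rel boundary. They form an extension of $Q$ by $\cT(K)$. The functional $\ell_k$ is $Q$-invariant, and dividing by its kernel gives a central extension of $Q$ by $\F$ with the stated cocycle. This extension is nonabelian, since $\ell_k(\kappa)=1$. That says exactly that the coefficient of $xy$ in its class is $1$.
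\end{proof}

We fix these $k$ and $q$. The next lemma is where the hypothesis on $G$ is used.

\begin{lem}\label{sylow}
If the Sylow pro-$2$ subgroups of $\wh G$ are not free, then there are a subgroup $H$ of finite index in $G$ and a homomorphism $\eta:H\to Q$ with $\eta^*q\ne0$ in $H^2(H;\F)$.
\end{lem}

\begin{proof}
A Sylow subgroup has a nonzero class $\omega$ in $H^2(-;\F)$. This class vanishes on some open normal subgroup, and the quotient by that subgroup is a finite $2$-group. So there are subgroups $P_1\supset P_2$, open in the Sylow subgroup and with $[P_1:P_2]=2$, such that $\omega$ is nonzero on $P_1$ and zero on $P_2$. By the Gysin sequence, $\omega|P_1=x'y'$ for some $x',y'\in H^1(P_1;\F)$.

Now $P_1$ is the intersection of the open subgroups of $\wh G$ containing it, so $x'$ and $y'$ extend to one of them. That subgroup is $\wh H$ for some $H$ of finite index in $G$, and $x'y'\neq0$ in $H^2(\wh H;\F)$. The map $H^2(\wh H;\F)\to H^2(H;\F)$ is injective, because a splitting over $H$ of a profinite extension extends to $\wh H$. So $x'y'\ne0$ in $H^2(H;\F)$.

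If $x'^2=y'^2=0$, take $\eta=(x',y')$. Otherwise there is $w:H\to\Z/2$ with $w^2\ne0$. The quadratic form $q$ is not identically zero on $Q$, so $q$ restricts nontrivially to some subgroup of order two. Let $\eta$ be $w$ followed by the inclusion of that subgroup. Then $\eta^*q=w^2$.
\end{proof}

\subsection{Reflection group technique}

\begin{proof}[Proof of Theorem \ref{main}]
Take $H$ and $\eta$ from Lemma \ref{sylow}, and let $\bar G$ be the finite quotient of $G$ by the normal core of $\ker\eta$. Let $Y$ be the product of copies, indexed by $\bar G$, of the closed surface of Euler characteristic $-1$. Then $\chi(Y)$ is odd. The group $\bar G$ acts on $Y$ by permuting the factors, and this action is free on an open dense set.

Choose coset representatives $g_1=1,g_2,\dots,g_m$ for $G/H$, and write $gg_i=g_{g(i)}h_i(g)$ with $h_i(g)\in H$. On the disjoint union $C_0=\{1,\dots,m\}\times K\times Y$ define homeomorphisms
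$$\Lambda_g(i,d,y)=\big(g(i),\,A_{\eta(h_i(g))}d,\,gy\big).$$
They depend only on the image of $g$ in $\bar G$, and on $\partial C_0$ they form a PL action of $\bar G$. This action is free on an open dense set. So we can attach free $\bar G$-orbits of $1$-handles to make $C_0$ connected. Call the result $C$, and extend each $\Lambda_g$ by permuting the handles. The manifold $C$ is aspherical. Its fundamental group $\Gamma$ is the free product of a free group and $m$ copies of $\pi_1K\times\pi_1Y$.

We now apply the reflection trick \cite[\S11.1]{Da}. Choose a $\bar G$-invariant flag PL triangulation $L$ of $\partial C$, with vertex set $I$. Let
$$M=\big((\Z/2)^I\times C\big)/\sim,$$
where the chambers labelled $\varepsilon$ and $\varepsilon+s$ are glued along the cell dual to the vertex $s\in I$. This is a closed aspherical PL manifold. Its fundamental group is described as follows. Let $\wt L$ be the preimage of $L$ in the universal cover of $C$, and let $R$ be the right-angled Coxeter group of $\wt L$. Then
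$$\pi=\ker\big(R\rtimes\Gamma\to(\Z/2)^I\big),$$
where the map kills $\Gamma$ and sends each vertex of $\wt L$ to its image in $I$. If $r\in R$ has image $\varepsilon$, then the chamber labelled $\varepsilon$ has fundamental group $r\Gamma r^{-1}$, up to conjugacy in $\pi$.

Each $\Lambda_g$ extends to $M$ by $(\varepsilon,p)\mapsto(g\varepsilon,\Lambda_gp)$. The homeomorphism
$$\delta(g,g')=\Lambda_g\Lambda_{g'}\Lambda_{gg'}^{-1}$$
is supported on the copies of $K\times Y$ in the chambers. On each of them it has the form $(A_eA_{e'}A_{ee'}^{-1})\times\id_Y$, so it is homotopic to the identity. Hence $g\mapsto\Lambda_g$ defines a homomorphism $\rho:G\to\Out(\pi)$.

We check the properties in the statement in turn.

\smallskip
\noindent(1) We first show that $\Gamma$ is malnormal in $R\rtimes\Gamma$. Suppose that $r\gamma r^{-1}\in\Gamma$, where $r\in R$ and $1\ne\gamma\in\Gamma$. Projecting to $\Gamma$ shows that $r$ commutes with $\gamma$. So the finite set of generators occurring in a reduced word for $r$ is $\gamma$-invariant. But $\Gamma$ is torsion free and acts freely on $\wt L$. So this set is empty and $r=1$. This proves malnormality. A central element of $\pi$ normalizes, and hence lies in, every conjugate $r\Gamma r^{-1}$. It is therefore trivial.

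The Klein bottle and the surface factors of $Y$ have nonpositively curved square structures. Taking products and wedges, we see that $\Gamma$ acts freely and cocompactly on a CAT(0) cube complex $X$. Choose equivariantly, for each vertex $s$ of $\wt L$, a finite convex subcomplex $X_s\subset X$, so large that $X_s$ meets $X_{s'}$ whenever $s$ and $s'$ are adjacent. For a simplex $\nu$ of $\wt L$ put $X_\nu=\bigcap_{s\in\nu}X_s$, with $X_\emptyset=X$. By the Helly property, $X_\nu$ is nonempty and convex.

Let $\Sigma$ be the Davis cube complex of $R$. Its vertex set is $R$, and each of its cubes has a type, which is a simplex of $\wt L$. Let $\Omega\subset\Sigma\times X$ be the union of the sets $\square\times X_\nu$, where $\square$ is a cube of type $\nu$. All the $X_\nu$ are contractible, so the projection $\Omega\to\Sigma$ is a homotopy equivalence and $\Omega$ is contractible.

The link of a vertex $(r,p)$ of $\Omega$ consists of the joins $\nu*\nu'$ in $\wt L*\operatorname{Lk}(p,X)$ such that the cube of $X$ spanned by $\nu'$ at $p$ lies in $X_s$ for every $s\in\nu$. This link is flag, because $\wt L$ and $\operatorname{Lk}(p,X)$ are flag and each $X_s$ is convex. It is finite, because $p$ lies in only finitely many $X_s$. So $\Omega$ is a locally finite CAT(0) cube complex.

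The group $R\rtimes\Gamma$ acts on $\Omega$, freely on the vertices and with finitely many orbits of them. Its torsion free finite index subgroup $\pi$ therefore acts freely and cocompactly. In particular $M$ is admissible and \eqref{mcg} applies.

\smallskip
\noindent(2) Let $t_1$ be the element $t$ in the first copy of $\pi_1K$ in $\Gamma$. Let $\ell:\oV(\pi)\to\F$ be the coefficient of the class of $t_1^{\pm k}$. For $h\in H$, the map $\Lambda_h$ preserves the chamber labelled $0$ and the first copy of $K\times Y$ in it. So $\ell$ is $H$-invariant.

The class of $\delta(h,h')$ in $\cT(M)=\oV(\pi)$ is the sum of the contributions of all the copies of $K\times Y$. Only the first copy in the chamber labelled $0$ is seen by $\ell$. Indeed, suppose that $v\in\pi$ conjugates an element of $r\Gamma r^{-1}$ to $t_1^{\pm k}$. By malnormality $vr\in\Gamma$, so $r\in\pi$ and the chamber is the one labelled $0$. Again by malnormality, elements of $\Gamma$ that are conjugate in $\pi$ are conjugate in $\Gamma$. Finally, nontrivial elements of the free factors of $\Gamma$ are conjugate only if they lie in the same factor and are conjugate there.

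By Theorem \ref{known}(b) and (d), and since $\chi(Y)$ is odd, we conclude that
$$\ell(\delta(h,h'))=\ell_k\big(A_{\eta(h)}A_{\eta(h')}A_{\eta(hh')}^{-1}\big),\qquad h,h'\in H .$$
Now $\delta$ is a cocycle for the pullback of \eqref{mcg} along $\rho$. So $\ell$ carries the class of this extension, restricted to $H$, to $\eta^*q\ne0$. Thus $\rho$ does not lift to $\pi_0\Homeo(M)$.

\smallskip
\noindent(3) The homomorphism $\rho$ factors through $\bar G$.

\smallskip
\noindent($3'$) Let $G_1\subset G$ have finite index and embed in a right-angled Artin group. By \cite{Ko}, this Artin group embeds in the mapping class group of a closed orientable surface $S$ of genus at least two, with the generators going to powers of Dehn twists. Twists that commute can be given disjoint supports, and all the supports can be made to miss a disc. So $G_1$ acts by homeomorphisms on $S'=S\#\RP^2$. Collapsing the M\"obius band shows that $G_1\to\Out(\pi_1S')$ is injective.

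Let $Y'=\prod_{G/G_1}S'$, with the coinduced action of $G$. Then $\chi(Y')$ is odd and $G\to\Out(\pi_1Y')$ is injective. Replace $M$ by $M\times Y'$ and $\Lambda_g$ by $\Lambda_g\times g$. The new $\rho$ is injective, and (1) still holds. The new cocycle is $\delta\times\id_{Y'}$. By Theorem \ref{known}(d), the coefficient of $(t_1^{\pm k},1)$ carries its restriction to $H$ to $\eta^*q$. So (2) holds as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}]
All the groups listed virtually embed in right-angled Artin groups \cite{Ag,CW,Ws}. So it is enough to check that $\operatorname{cd}_2\wh G\ge2$ when $G$ is not free. This holds whenever a subgroup of finite index has two classes in $H^1(-;\F)$ with nonzero product.

Closed aspherical surfaces have such classes. A right-angled Artin group that is not free retracts onto $\Z^2$. A limit group that is not free contains the group of a closed aspherical surface \cite{Wi2}, and a subgroup of finite index retracts onto it \cite{Wi1}. Finally, a closed hyperbolic $3$-manifold group is good in the sense of Serre \cite{AFW}, so $H^3(\wh G;\F)\ne0$.

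For non-free right-angled Artin groups and orientable surface groups, $G$ itself has classes $x',y'$ with $x'^2=y'^2=0$ and $x'y'\ne0$. So we can take $H=G$. The factor $Y$ served only to let us attach the $1$-handles, and we may now take $C=K$. We may also take $G_1=G$. The resulting manifold has dimension $17+2=19$.
\end{proof}

\begin{rem}
Closed subgroups of free pro-$2$ groups are free. So the first part of Theorem \ref{main} applies whenever $\wh G$ contains an involution or a copy of $\Z_2\times\Z_2$, where $\Z_2$ denotes the $2$-adic integers. This covers every subgroup of finite index in $SL_n(\Z)$, $n\ge3$, or in the mapping class group of a closed orientable surface of genus at least two. In both cases there is a subgroup $\Z^2$ that maps injectively to a unipotent subgroup under an integral representation of $G$.
\end{rem}

\subsection{Invariant measure technique}

The last argument uses Schwartzman's asymptotic cycles \cite{Sc}; see \cite{GK} for related applications to groups of homeomorphisms.

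\begin{proof}[Proof of Theorem \ref{virtual}]
Let $\mathcal U$ be the group of upper unitriangular integer $3\times3$ matrices, and let $z$ generate its center. Let $a\in SL_2(\Z)$ be hyperbolic. The group $\langle a\rangle\times\mathcal U$ acts faithfully on $\Z^6=\Z^2\otimes\Z^3$. Put
$$\Pi=\Z^6\rtimes(\langle a\rangle\times\mathcal U),\qquad
\pi=\Z^6\rtimes(\langle a\rangle\times\langle z\rangle).$$
Then $\pi$ is the fundamental group of a $T^6$-bundle $M$ over $T^2$. An element of $\Pi$ that centralizes $\pi$ lies in $\Z^6$ and is fixed by $a$, so it is trivial. Hence $\pi$ is centerless and $G=\Pi/\pi\cong\Z^2$ embeds in $\Out(\pi)$.

Suppose that a subgroup $G'$ of finite index acts on $M$, inducing this outer action. Since $\pi$ is centerless, the group of all lifts to the universal cover is the preimage of $G'$ in $\Pi$. Divide by the normal subgroup $\Z^6\rtimes\langle a\rangle$. We get an action of a finite index subgroup $\mathcal U'\subset\mathcal U$ on an infinite cyclic cover $M_\infty$ of $M$, in which $z$ generates the deck group.

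Choose a continuous $u:M_\infty\to\R$ with $u(zp)=u(p)+1$. For $h\in\mathcal U'$ the function $u\circ h-u$ descends to $M$, because $z$ is central. The abelian group $G'$ preserves a probability measure $\mu$ on $M$. So
$$h\mapsto\int_M(u\circ h-u)\,d\mu$$
is a homomorphism $\mathcal U'\to\R$ taking $z$ to $1$. This is impossible, since a nonzero power of $z$ is a commutator in $\mathcal U'$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ag} I. Agol, \emph{The virtual Haken conjecture}, Doc. Math. 18 (2013).
\bibitem{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-manifold groups}, European Math. Soc., 2015.
\bibitem{AB} M. Atiyah and R. Bott, \emph{A Lefschetz fixed point formula for elliptic complexes II}, Ann. of Math. 88 (1968).
\bibitem{AS} M. Atiyah and G. Segal, \emph{The index of elliptic operators II}, Ann. of Math. 87 (1968).
\bibitem{BL} A. Bartels and W. L\"uck, \emph{The Borel conjecture for hyperbolic and CAT(0)-groups}, Ann. of Math. 175 (2012).
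\bibitem{BW} J. Block and S. Weinberger, \emph{On the generalized Nielsen realization problem}, Comment. Math. Helv. 83 (2008).
\bibitem{BuL} D. Burghelea and R. Lashof, \emph{The homotopy type of the space of diffeomorphisms I, II}, Trans. Amer. Math. Soc. 196 (1974).
\bibitem{BuL2} D. Burghelea and R. Lashof, \emph{Geometric transfer and the homotopy type of the automorphism groups of a manifold}, Trans. Amer. Math. Soc. 269 (1982).
\bibitem{BLR} D. Burghelea, R. Lashof and M. Rothenberg, \emph{Groups of automorphisms of manifolds}, Lecture Notes in Math. 473, Springer, 1975.
\bibitem{BKKT} M. Bustamante, M. Krannich, A. Kupers and B. Tshishiku, \emph{Mapping class groups of exotic tori and actions by $SL_d(\Z)$}, Trans. Amer. Math. Soc. Ser. B 11 (2024).
\bibitem{CWY} S. Cappell, S. Weinberger and M. Yan, \emph{Closed aspherical manifolds with center}, J. Topol. 6 (2013).
\bibitem{CW} J. Crisp and B. Wiest, \emph{Embeddings of graph braid and surface groups in right-angled Artin groups and braid groups}, Algebr. Geom. Topol. 4 (2004).
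\bibitem{DL} J. F. Davis and W. L\"uck, \emph{On Nielsen realization and manifold models}, Trans. Amer. Math. Soc. 377 (2024).
\bibitem{Da} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton Univ. Press, 2008.
\bibitem{ELPUW} N.-E. Enkelmann, W. L\"uck, M. Pieper, M. Ullmann and C. Winges, \emph{On the Farrell--Jones conjecture for Waldhausen's $A$-theory}, Geom. Topol. 22 (2018).
\bibitem{GK} \'S. Gal and J. K\c edra, \emph{On distortion in groups of homeomorphisms}, J. Mod. Dyn. 5 (2011).
\bibitem{Ha} A. Hatcher, \emph{Concordance spaces, higher simple-homotopy theory, and applications}, Proc. Sympos. Pure Math. 32, Part 1, 1978.
\bibitem{HW} A. Hatcher and J. Wagoner, \emph{Pseudo-isotopies of compact manifolds}, Ast\'erisque 6, 1973.
\bibitem{Ig} K. Igusa, \emph{What happens to Hatcher and Wagoner's formula for $\pi_0C(M)$ when the first Postnikov invariant of $M$ is nontrivial?}, Lecture Notes in Math. 1046, Springer, 1984.
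\bibitem{Ke} S. Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. 117 (1983).
\bibitem{Ko} T. Koberda, \emph{Right-angled Artin groups and a generalized isomorphism problem for finitely generated subgroups of mapping class groups}, Geom. Funct. Anal. 22 (2012).
\bibitem{Kr} C. Kremer, \emph{On the Nielsen realisation problem for cyclic groups of prime order}, arXiv:2608.30620.
\bibitem{Ma} V. Markovic, \emph{Realization of the mapping class group by homeomorphisms}, Invent. Math. 168 (2007).
\bibitem{Mo} S. Morita, \emph{Characteristic classes of surface bundles}, Invent. Math. 90 (1987).
\bibitem{OAI} OpenAI, \emph{Nonhomeomorphic closed aspherical four-manifolds with the same homotopy type}, preprint, 2026, github.com/openai/math.
\bibitem{RS} F. Raymond and L. Scott, \emph{Failure of Nielsen's theorem in higher dimensions}, Arch. Math. 29 (1977).
\bibitem{Sc} S. Schwartzman, \emph{Asymptotic cycles}, Ann. of Math. 66 (1957).
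\bibitem{Se} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.
\bibitem{Sw} R. Switzer, \emph{Algebraic topology: homotopy and homology}, Springer, 1975.
\bibitem{Wa} C. T. C. Wall, \emph{Surgery on compact manifolds}, 2nd ed., Amer. Math. Soc., 1999.
\bibitem{We} C. Wegner, \emph{The $K$-theoretic Farrell--Jones conjecture for CAT(0)-groups}, Proc. Amer. Math. Soc. 140 (2012).
\bibitem{Wi1} H. Wilton, \emph{Hall's theorem for limit groups}, Geom. Funct. Anal. 18 (2008).
\bibitem{Wi2} H. Wilton, \emph{Essential surfaces in graph pairs}, J. Amer. Math. Soc. 31 (2018).
\bibitem{Ws} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton Univ. Press, 2021.
\end{thebibliography}

\end{document}
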